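\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tm}{\widetilde{\mathfrak{m}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tT}{\widetilde{\mathbb{T}}}
\newcommand{\tl}{\widetilde{\lambda}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
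\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Tate--Shafarevich groups of adjoint motives]{On Tate--Shafarevich groups of adjoint motives and a conjecture of Bloch and Kato}
\author{Claude}
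\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cE$ be an elliptic curve without complex multiplication over a totally real or CM field. We prove that the Tate--Shafarevich group of the motive $\Sym^{2m}h_1(\cE)(-m)$ is finite for every $m\geq 1$, as conjectured by Bloch and Kato. More generally, we show that the integral adjoint Selmer group of a regular algebraic cuspidal automorphic representation of $\GL_n$ vanishes at every sufficiently large prime $p$ at which the residual representation has large image and is generic at the ramified places. We assume neither self-duality nor any splitting condition on $p$. The main step attaches Fontaine--Laffaille representations to first-order deformations of mod~$p$ Hecke eigenclasses, using the units of the field to shift cohomological degrees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

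Let $M$ be a pure motive over a number field $F$, and let $T=\prod_pT_p$ be a Galois-stable lattice in its \'etale realisations. Bloch and Kato attach to $T$ Selmer groups $\Sel(F,T_p)\subset H^1(F,T_p\otimes\Q_p/\Z_p)$ and a Tate--Shafarevich group
\[
\Sha(F,T)=\bigoplus_p \Sel(F,T_p)/\Sel(F,T_p)_{\mathrm{div}},
\]
whose order appears in their formula for the special value of the $L$-function.

\begin{conjecture}[{\cite[Conj.~5.15]{BK}, \cite{Fl90}}]
The group $\Sha(F,T)$ is finite.
\end{conjecture}

The conjecture does not depend on the lattice, and by Flach's duality \cite{Fl90} it holds for $M$ if and only if it holds for $M^\vee(1)$. Each summand of $\Sha(F,T)$ is finite, so the problem is to show that almost all of them vanish. Theorems on Selmer groups with $\Q_p$-coefficients give no information about this. We prove the conjecture for the even symmetric powers of elliptic curves, at the edge of the critical strip.

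\begin{theorem}[Corollary~\ref{cor_sym}]\label{thm_intro}
Let $F$ be a totally real or CM field, let $\cE/F$ be an elliptic curve with $\End(\cE_{\overline F})=\Z$, and let $m\geq1$. Put $T_p=\Sym^{2m}(T_p\cE)(-m)$. Then $\Sel(F,T_p)=0$ for all but finitely many $p$. In particular, $\Sha(F,T)$ and $\Sha(F,T(1))$ are finite.
\end{theorem}

The same holds for non-CM newforms of weight at least $2$. Both statements follow from Theorem~\ref{thm_main}, which treats the adjoint representation of a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$.

For $F=\Q$ and $m=1$, Theorem~\ref{thm_intro} goes back to Flach \cite{Fl92} and Wiles \cite{Wiles}. It was extended to newforms in \cite{DFG} and to Hilbert modular forms in \cite{Dim}. When $F$ is totally real and $m$ is odd, the motive is critical and lies within the scope of the conjugate self-dual Taylor--Wiles method \cite{CHT}. In all other cases it is not critical, and one is in the situation of positive defect studied by Calegari and Geraghty \cite{CG}. We know of no earlier proof of finiteness in these cases, the first of which is the fourth symmetric power of an elliptic curve over $\Q$.

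With $\Q_p$-coefficients much more is known. Following \cite{NT,AC}, A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have shown that each of the groups $\Sel(F,T_p)$ in Theorem~\ref{thm_intro} is finite. Together with our result, this shows that the whole group $\bigoplus_p\Sel(F,T_p)$ is finite.

The closest earlier work is that of Calegari, Geraghty and Harris \cite{CGH}. They observed that the vanishing of cohomology required in \cite{CG} holds for large $p$. From this they deduced a version of Theorem~\ref{thm_main}, conditional on a conjecture about local-global compatibility for torsion classes. They also pointed out two obstacles to an unconditional proof: the known compatibility theorems hold only modulo a nilpotent ideal, and they require $p$ to split in an imaginary quadratic subfield of $F$ (see \cite{ACC,CN}). For a single prime one removes the second obstacle by base change. Here this is not possible. The primes dividing the torsion in the cohomology have to be excluded, so the field must be chosen before $p$, and for any finite list of CM fields a positive proportion of primes fail the splitting condition in all of them.

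Our argument uses only first-order deformations, and no patching. Let $F$ be an imaginary CM field of degree $2f$, and put $q_0=fn(n-1)/2$ and $l_0=nf-1$. For large $p$, the $\pi$-part of the mod~$p$ cohomology of $\GL_n/F$ starts in degree $q_0$. It has dimension $1$ there, and dimension $l_0$ in the next degree. Choose a set $Q$ of Taylor--Wiles places which kills the dual Selmer group. There is an exact sequence
\[
0\to H^1_{\emptyset}\to H^1_Q\xrightarrow{\ \res\ }\Hom(\Delta_Q,k),\qquad \dim H^1_Q=n|Q|-l_0,\quad \dim\Hom(\Delta_Q,k)=n|Q|,
\]
where $H^1_\emptyset$ is the mod~$p$ Selmer group and $\res$ records ramification at $Q$. Each $w\in\Hom(\Delta_Q,k)$ deforms the coefficient system over the dual numbers $k[\epsilon]$, and the obstruction to lifting the eigenclass lies in degree $q_0+1$. The eigenclass therefore lifts for all $w$ in a subspace of dimension at least $n|Q|-l_0$. If each lift has a Fontaine--Laffaille Galois representation with ramification $w$, then $H^1_\emptyset=0$. In defect zero, the idea of bounding a Selmer group by constructing ramified classes is due to Wiles \cite[Ch.~3]{Wiles}; see also \cite{KP}. The obstruction map is one of Venkatesh's derived Hecke operators \cite{Ven}.

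The Galois representations are constructed in Theorem~\ref{thm_lgc}. As in \cite{ACC}, we move the class into the middle degree of the boundary cohomology of $U(n,n)$ and apply the theorem of Caraiani and Scholze \cite{CS}. To do so, we twist by a mod~$p$ Hecke character whose weight is not that of any algebraic Hecke character. This has two effects.

First, the units of $F$ act non-trivially on the twisted coefficient lattice, but trivially on its reduction. A mod~$p$ class in degree $q_0$ then reappears as an \emph{integral} class in each of the next $f-1$ degrees, with the same Hecke action. Second, the weight can be chosen independently at the $f$ infinite places, so that the unipotent radical of the Siegel parabolic shifts the degree by a prescribed multiple of $n^2$. If $f>n^2$, the two shifts together reach the middle degree. No nilpotent ideal arises, and the decomposition of $p$ plays no role. The centre of $\GL_n$ is also used to shift degrees in the ordinary case of \cite[\S5]{ACC}. We separate the two halves of the resulting $2n$-dimensional representation by a form of Scholze's twisting argument \cite[\S5.3]{Sch}.

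\subsection*{Outline}
Section~\ref{sec_prelim} fixes our conventions for cohomology and Hecke operators and states the results we quote. Section~\ref{sec_lgc} constructs the first-order Galois deformations. Section~\ref{sec_main} contains the Taylor--Wiles argument and the application to symmetric powers.

\subsection*{Notation and conventions}
Absolute Galois groups are written $\Gamma_F$. For a set $S$ of rational primes, $\Gamma_{F,S}$ is the maximal quotient unramified outside $S$. At a finite place $v$ we have the residue field $k_v$ of order $q_v$, the Weil group $W_v$ and a geometric Frobenius $\Frob_v$, which has degree $1$. The Artin map sends uniformisers to geometric Frobenius elements, and we use it to identify Galois characters with Hecke characters. The cyclotomic character $\kappa$ has Hodge--Tate weight $-1$, and $\rec^T$ is the local Langlands correspondence in the Tate normalisation. For a CM field $F$ we write $F^+$ for the maximal real subfield and $c$ for complex conjugation.

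We fix $\iota\colon\Qpb\cong\C$ and often omit it. The coefficient field $E\subset\Qpb$ is a sufficiently large finite extension of $\Q_p$, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. A bar denotes reduction modulo $\varpi$, and $\epsilon^2=0$. By $\ad$ we mean the full adjoint representation, of rank $n^2$.

Much of \cite{ACC} assumes that the $p$-adic places of $F^+$ split in $F$. What we take from that paper concerns complex automorphic representations, compatible systems and Hecke algebras away from $p$, and does not involve this assumption.

\section{Preliminaries}\label{sec_prelim}

In Sections~\ref{sec_prelim} and~\ref{sec_lgc}, $n\geq2$ and $F$ is a CM field containing an imaginary quadratic field $F_0$. We assume that $f=[F^+:\Q]>n^2$ and put
\[
d=n^2f,\qquad q_0=fn(n-1)/2,\qquad l_0=nf-1.
\]
We fix a multiple $N\geq3$ of the discriminant of $F$, and a prime $p>2n$ not dividing $N\cdot|\GL_n(\cO_F/N)|$. Let $\Sigma$ be the set of places of $F$ whose residue characteristic splits in $F_0$ and does not divide $pN$. It has density one.

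\subsection{Cohomology and Hecke operators}
Let $\Psi$ be the $n\times n$ matrix with ones on the antidiagonal, and let $\tG/\cO_{F^+}$ be the quasi-split unitary group of the form $\left(\begin{smallmatrix}0&\Psi\\-\Psi&0\end{smallmatrix}\right)$. Its block upper triangular parabolic is $P=G\ltimes U$. Here $G=\operatorname{Res}_{\cO_F/\cO_{F^+}}\GL_n$ is embedded by $g\mapsto\diag(\Psi\,{}^t(g^c)^{-1}\Psi,\,g)$, and $U_{F^+}$ is a vector group of dimension $n^2$. We write $\A^\infty$ for the finite adeles of $F^+$.

Let $H$ be $G$ or $\tG$, and let $K=K^p\times H(\cO_{F^+,p})$ be a compact open subgroup of $H(\A^\infty)$. Let $A$ be a finitely generated $\cO$-module with a continuous action of $K$, such that $K^p$ acts through a finite quotient. We put
\[
I_K(A)=\{\phi\colon H(\A^\infty)\to A \mid \phi(gx)=x^{-1}\phi(g)\text{ for }x\in K\},\qquad H^i(K,A)=H^i\big(H(F^+),I_K(A)\big),
\]
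where $H(F^+)$ acts by left translation. For neat $K$, this is the cohomology of the locally symmetric space of level $K$. If $K'\subset K$ is normal of index prime to $p$, then $H^i(K,A)=H^i(K',A)^{K/K'}$. When $H=G$, an element of $F^\times\cap K$ acts on $I_K(A)$ through its action on $A$. Being central in $\GL_n(F)$, it acts trivially on $H^i(K,A)$.

As in \cite{Hev}, we take our Hecke operators from the integral Bernstein centre. Let $v\nmid p$ and $\sigma\in W_v$. By \cite{HM}, the centre of the category of smooth $\cO[\GL_n(F_v)]$-modules contains an element $t_v(\sigma)$ which acts on each irreducible $\Qpb$-representation $\pi_v$ by $\tr\rec^T(\pi_v)(\sigma)$. It acts on the functions on $G(\A^\infty)$ which are smooth at $v$, and commutes with left and right translations. It therefore acts on $I_K(A)$ and $H^i(K,A)$ for every $K$, functorially in $A$.

Let $\T$ be the polynomial $\cO$-algebra on the $t_v(\sigma)$ for $v\in\Sigma$ and $\sigma\in W_v$. A place $v\in\Sigma$ above $\bar v$ identifies $\tG(F^+_{\bar v})$ with $\GL_{2n}(F_v)$, and we define operators $\tilde t_v(\sigma)$ and an algebra $\tT$ in the same way. Since $p>2n$, a maximal ideal of $\T$ or $\tT$ determines the eigenvalues of all spherical operators at the unramified places in $\Sigma$. Define $\cS\colon\tT\to\T$ by
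\[
\cS\big(\tilde t_v(\sigma)\big)=t_v(\sigma)+t'_v(\sigma),\qquad t'_v(\sigma)=\kappa(\sigma)^{1-2n}\,t_{v^c}\big((\sigma^c)^{-1}\big).
\]

\begin{lemma}\label{lem_hecke}
Let $v\in\Sigma$.
\begin{enumerate}
\item If $\Pi$ is a smooth $\cO[\GL_n(F_v)]$-module and $\psi\colon F_v^\times\to\cO^\times$ is a smooth character, then $t_v(\sigma)$ acts on $\Pi\otimes(\psi\circ\det)$ as $\psi(\sigma)t_v(\sigma)$ acts on $\Pi$.
\item If $\Pi$ is a smooth $\cO[G(F^+_{\bar v})]$-module, then $\tilde t_v(\sigma)$ acts on its unnormalised parabolic induction to $\tG(F^+_{\bar v})$ through the action of $\cS(\tilde t_v(\sigma))$ on $\Pi$.
\item There are commuting homomorphisms $u_{v,1},\dots,u_{v,n}$ from $F_v^\times$ to the units of the pro-$v$ Iwahori--Hecke algebra of $\GL_n(F_v)$ over $\cO$, with the following properties. For $x\in\cO_{F_v}^\times$, the operator $u_{v,i}(x)$ is translation by the diagonal matrix with $x$ in position $i$ and $1$ elsewhere. On pro-$v$ Iwahori invariants, $t_v(\sigma)=\sum_iu_{v,i}(\Art^{-1}\sigma)$.
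\end{enumerate}
\end{lemma}

\begin{proof}
For representations over $\Qpb$, parts (1) and (2) follow from \cite{Ber} and the compatibility of $\rec$ with twisting and supercuspidal support. Part (3) is \cite[Prop.~2.2.7]{ACC}. The identities then hold on $\cO$-flat modules. Every smooth module is a quotient of an $\cO$-flat one, and the three functors involved are exact.
\end{proof}

For each $\tau\colon F^+\to E$ choose an extension $\tilde\tau\colon F\to E$. It identifies $\tG\times_\tau\cO$ with $\GL_{2n}$. A dominant weight $\mu\in(\Z^n)^{\Hom(F,E)}$ of $G$ then has $\tau$-component $(-w_0\mu_{\tilde\tau c},\,\mu_{\tilde\tau})$, where $w_0$ reverses the order of the entries. We write $V_\mu$ for the dual Weyl module of highest weight $\mu$ over $\cO$, viewed as a representation of $\GL_n(\cO_{F,p})$. We define $V_{\tl}$ similarly for a dominant weight $\tl\in(\Z^{2n})^{\Hom(F^+,E)}$ of $\tG$.

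We shall use the following fact for both $F$ and $F^+$. It follows by considering digits in base $p$, since $p$ is unramified:
\begin{equation}\label{eq_digits}
\text{if }|c_\tau|\leq p-2\text{ for all }\tau\text{ and }\textstyle\prod_\tau\bar\tau^{\,c_\tau}=1\text{ on }(\cO_F/p)^\times,\text{ then all }c_\tau=0.
\end{equation}

\subsection{Galois representations and the unitary group}

\begin{definition}
A \emph{Taylor--Wiles prime} for a mod~$p$ representation $\bar r$ of $\Gamma_F$ is a rational prime $\ell\nmid pN$ which splits completely in $F(\zeta_p)$, and such that for every $v\mid\ell$ the representation $\bar r$ is unramified at $v$ and $\bar r(\Frob_v)$ has distinct eigenvalues.
\end{definition}

A representation which has a Taylor--Wiles prime is decomposed generic in the sense of \cite{CS,CN}.

\begin{theorem}[{\cite{HLTT,Sch,Var}, \cite[Thm.~4.3.1]{CN}}]\label{thm_gln}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$ of weight $\lambda$. There is a semisimple representation $r_\iota(\pi)\colon\Gamma_F\to\GL_n(\Qpb)$ with the following properties.
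\begin{enumerate}
\item For $v\nmid p$, its trace on $W_v$ is that of $\rec^T(\pi_v)$, and it is unramified at $v$ if $\pi_v$ is.
\item Suppose that $\pi$ is unramified above $p$, and that $\bar r_\iota(\pi)$ is absolutely irreducible and decomposed generic. Then $r_\iota(\pi)$ is crystalline above $p$, with $\tau$-Hodge--Tate weights $\lambda_{\tau,i}+n-i$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm_unitary}
Let $\tilde\pi$ be a cuspidal automorphic representation of $\tG(\A_{F^+})$ which is cohomological for $V_{\tl}$ and unramified above $p$. There is a semisimple representation $r_\iota(\tilde\pi)\colon\Gamma_F\to\GL_{2n}(\Qpb)$ with the following properties.
\begin{enumerate}
\item It is unramified above each prime $\ell\nmid pN$ above which $\tilde\pi$ is unramified.
\item For $v\in\Sigma$ and $\sigma\in W_v$, the operator $\tilde t_v(\sigma)$ acts on $\tilde\pi$ by $\tr r_\iota(\tilde\pi)(\sigma)$.
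\item It is crystalline above $p$. Its Hodge--Tate weights are $\tl_{\tau,i}+2n-i$ at $\tilde\tau$ and $i-1-\tl_{\tau,i}$ at $\tilde\tau c$.
\end{enumerate}
\end{theorem}

This is \cite[Thm.~2.3.3]{ACC}, apart from crystallinity when $p$ does not split in $F_0$, which comes from the same construction. Indeed, Shin's base change \cite{Shin} (see also \cite[Thm.~1.2]{HLTT}) is unramified above every rational prime at which $F$ and $\tilde\pi$ are unramified, and in particular above $p$. It is an isobaric sum of twists of conjugate self-dual regular algebraic cuspidal representations. Their Galois representations are therefore crystalline above $p$ \cite[Thm.~2.1.1]{BLGGT}.

\begin{theorem}[Caraiani--Scholze]\label{thm_cs}
Let $\tm\subset\tT$ be the maximal ideal defined by the traces of a semisimple representation $\Gamma_F\to\GL_{2n}(k)$ which has length $2$ over $\bar k$ and has a Taylor--Wiles prime. Let $\tK$ be neat. Then $H^d(\tK,V_{\tl})_{\tm}$ is $\cO$-torsion free, and the restriction map
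\[
H^d(\tK,V_{\tl})_{\tm}\to H^d\big(P(F^+),I_{\tK}(V_{\tl})\big)_{\tm}
\]
is surjective.
\end{theorem}

\begin{proof}
Let $X$ be the locally symmetric space of level $\tK$, and $\partial X$ its Borel--Serre boundary. By \cite[Thm.~1.1]{CS}, at every principal level the cohomology with coefficients in $k$ satisfies $H^i_{\tm}=0$ for $i<d$ and $H^i_{c,\tm}=0$ for $i>d$. By Hochschild--Serre, the same holds on $X$ with coefficients in $\Vb_{\tl}$. It follows that $H^d(X,V_{\tl})_{\tm}$ is torsion free and surjects onto $H^d(\partial X,V_{\tl})_{\tm}$.

The target of the map in the statement is the cohomology of the open stratum $X^P\subset\partial X$. The image of $H^d(\partial X)$ in $H^d(X^P)$ contains the image of $H^d_c(X^P)$, so it suffices to see that the boundary cohomology of $X^P$ vanishes at $\tm$. The strata of this boundary belong to parabolic subgroups properly contained in $P$, whose Levi quotients are products of at least two general linear groups. By \cite[Cor.~5.4.3]{Sch}, their mod~$p$ eigensystems have Galois representations of length at least $4$. (Compare \cite[Thm.~2.4.2]{ACC}.)
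\end{proof}

\subsection{Bloch--Kato Selmer groups}
For a lattice $T$ in a $p$-adic representation $V$ of $\Gamma_F$, the group $\Sel(F,T)$ consists of the classes in $H^1(F,V/T)$ whose restriction to every place $v$ lies in the image of $H^1_f(F_v,V)$. Such a class is unramified at each $v\nmid p$ at which $V$ is.

Let $v\mid p$, and fix an integer $B\geq0$ with $2B\leq p-2$. We call a finite $\Z_p[\Gamma_{F_v}]$-module \emph{Fontaine--Laffaille} if it lies in the essential image of the Fontaine--Laffaille functor for the interval $[-B,p-2-B]$. This class is closed under subquotients. It contains the finite quotients of lattices in crystalline representations with Hodge--Tate weights in $[-B,B]$; see \cite[\S2.4.1]{CHT}.

\begin{lemma}\label{lem_fl}
Let $\Lambda$ be an $\cO$-lattice in an $n$-dimensional crystalline representation of $\Gamma_{F_v}$ whose $\tau$-Hodge--Tate weights are distinct and lie in $[-B,B]$, for each $\tau$. Let $\cL(\Lambda)\subset H^1(F_v,\ad\overline\Lambda)$ be the set of classes of Fontaine--Laffaille self-extensions of $\overline\Lambda$.
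\begin{enumerate}
\item $\cL(\Lambda)$ is a subspace of dimension $\dim H^0(F_v,\ad\overline\Lambda)+[F_v:\Q_p]\,n(n-1)/2$.
\item It contains every class $x$ whose image in $H^1(F_v,\ad\Lambda\otimes E/\cO)$ comes from $H^1_f(F_v,\ad\Lambda\otimes E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Cor.~2.4.3]{CHT}. In (2), for large $e$ the class $\varpi^{e-1}x\in H^1(F_v,\ad\Lambda/\varpi^e)$ is the reduction of the class of a crystalline self-extension of $\Lambda$. Hence $(\Lambda/\varpi^e)^2$, with the action
\[
g(y,z)=(gy+\varpi^{e-1}x(g)gz,\ gz),
\]
is Fontaine--Laffaille. Take the submodule where $y\in\varpi^{e-1}\Lambda$, and divide by the submodule where $y=0$ and $z\in\varpi\Lambda$. The result is the extension with class $x$.
\end{proof}

\section{Galois representations for first-order eigenclasses}\label{sec_lgc}

Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$, of weight $\lambda$ and conductor dividing $N$. Let $\rho\colon\Gamma_F\to\GL_n(\cO)$ be a model of $r_\iota(\pi)$, and let $\m\subset\T$ be the kernel of $t_v(\sigma)\mapsto\tr\rb(\sigma)$. Choose an integer $h$ with $|\lambda_{\tau,i}|\leq h$ for all $\tau$ and $i$, and put $B=3h+5n$. Throughout this section we assume:
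\begin{itemize}
\item $p>4nB+1$;
\item $\rb$ is absolutely irreducible and has infinitely many Taylor--Wiles primes.
\end{itemize}

Let $s$ be the integer with $q_0<n^2s\leq q_0+n^2$. Then $0<s<f$. We call $s$ of the embeddings $\tau\colon F^+\to E$ \emph{short} and the other $f-s$ \emph{long}, and we put
\[
a_{\tilde\tau c}=0,\qquad a_{\tilde\tau}=\begin{cases}-(2h+2n)&\tau\text{ short},\\ \phantom{-(}2h+2n&\tau\text{ long}.\end{cases}
\]
Note that $a_{\tilde\tau}+a_{\tilde\tau c}$ depends on $\tau$. Let $\mu=\lambda+a$, so that $V_\mu=V_\lambda\otimes\prod_{\tau\colon F\to E}\tau(\det)^{a_\tau}$, and define
\[
\tl_\tau=\begin{cases}(-w_0\mu_{\tilde\tau c},\ \mu_{\tilde\tau})&\tau\text{ short},\\ (\mu_{\tilde\tau}-n,\ -w_0\mu_{\tilde\tau c}+n)&\tau\text{ long}.\end{cases}
\]
This weight is dominant, and its entries have absolute value at most $3h+3n$. The Hodge--Tate weights in Theorem~\ref{thm_unitary}(3) therefore lie in $[-B,B]$. We write $\tV=V_{\tl}$.

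For $v\mid p$, choose a crystalline character $\xi_v\colon\Gamma_{F_v}\to\cO^\times$ which equals $\prod_{\tau\colon F_v\to E}\tau^{-a_\tau}$ on $\cO_{F_v}^\times$. By Theorem~\ref{thm_gln}(2), Lemma~\ref{lem_fl} applies to $\rho|_{\Gamma_{F_v}}\otimes\xi_v$. We put
\[
\cL_v=\cL(\rho|_{\Gamma_{F_v}}\otimes\xi_v)\subset H^1(F_v,\ad\rb).
\]

\begin{theorem}\label{thm_lgc}
Let $K=K^p\times\GL_n(\cO_{F,p})$ be an open subgroup of $\GL_n(\widehat\cO_F)$. Let $S$ be a finite set of primes, containing those which divide $pN$, such that $K\supset\GL_n(\cO_F\otimes\Z_\ell)$ for all $\ell\notin S$. Suppose that
\begin{enumerate}
\item[(a)] the index of $F^\times\cap K$ in $\cO_F^\times$ is prime to $p$;
\item[(b)] $H^i(K,\Vb_\lambda)_\m=0$ for $i<q_0$.
\end{enumerate}
Let $\theta\colon\T\to k[\epsilon]$ be an $\cO$-algebra homomorphism which kills the annihilator of $H^{q_0}(K,\Vb_\lambda)_\m$. Then there is a lift $\rho_\theta\colon\Gamma_{F,S}\to\GL_n(k[\epsilon])$ of $\rb$ such that:
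\begin{enumerate}
\item $\tr\rho_\theta(\sigma)=\theta(t_v(\sigma))$ for all $v\in\Sigma$ and all $\sigma\in W_v$ of degree between $1$ and $n$;
\item for $v\mid p$, the class of $\rho_\theta|_{\Gamma_{F_v}}$ lies in $\cL_v$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. We may enlarge $E$ in the course of it, because a lift of $\rb$ with traces in $k[\epsilon]$ descends to $k[\epsilon]$ and is determined by its trace \cite{Car}.

\subsection{Shifting degrees with units}

\begin{lemma}\label{lem_shift}
Let $\cG$ be a group. Let $Z\subset\cG$ be a finitely generated central subgroup of rank $r$, without $p$-torsion, such that $\Hom(\cG,k)\to\Hom(Z,k)$ is surjective. Let $M$ be an $\cO$-flat $\T[\cG]$-module on which $Z$ acts by a non-trivial character $\chi\colon Z\to1+\varpi\cO$. Let $\mathfrak n\subset\T$ be a maximal ideal with $H^a(\cG,\Mb)_{\mathfrak n}=0$ for $a<q$. Then for $0\leq i<r$ there is a $\T$-linear injection
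\[
H^q(\cG,\Mb)_{\mathfrak n}\hookrightarrow H^{q+i+1}(\cG,M)_{\mathfrak n}.
\]
\end{lemma}

\begin{proof}
The groups $C^b=H^b(Z,\cO(\chi))$ have finite length. They are computed by the Koszul complex $\wedge^\bullet\cO^r$, whose differential is, in a suitable basis, the wedge product with $\varpi^ee_1$ for some $e\geq1$. The image $\overline C{}^i$ of $C^i$ in $H^i(Z,k)=\wedge^ik^r$ is thus $e_1\wedge(\wedge^{i-1}k^r)$, which is a proper subspace for $i<r$. Since $H^*(Z,k)$ is generated in degree one, we can choose $y\in H^i(\cG,k)$ with $y|_Z\notin\overline C{}^i$.

Consider the Hochschild--Serre spectral sequences for $Z\subset\cG$, localised at $\mathfrak n$:
\[
E_2^{a,b}(\Mb)=H^a(\cG/Z,\Mb)_{\mathfrak n}\otimes H^b(Z,k),\qquad E_2^{a,b}(M)=H^a(\cG/Z,M\otimes_\cO C^b)_{\mathfrak n}.
\]
The first shows that $H^a(\cG/Z,\Mb)_{\mathfrak n}=0$ for $a<q$, and that inflation is an isomorphism in degree $q$. As $M\otimes C^b$ is a successive extension of copies of $\Mb$, both spectral sequences vanish in the columns $a<q$. We obtain a commutative square whose horizontal arrows are edge maps:
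\[
\begin{array}{ccc}
H^{q+i}(\cG,M)_{\mathfrak n}&\longrightarrow&E_2^{q,i}(M)\\
\downarrow&&\downarrow\\
H^{q+i}(\cG,\Mb)_{\mathfrak n}&\longrightarrow&H^q(\cG,\Mb)_{\mathfrak n}\otimes H^i(Z,k).
\end{array}
\]
The right-hand arrow lands in $H^q(\cG,\Mb)_{\mathfrak n}\otimes\overline C{}^i$. For $x\in H^q(\cG,\Mb)_{\mathfrak n}$, the bottom arrow sends $x\cup y$ to $\pm x\otimes y|_Z$. So if $x\neq0$, then $x\cup y$ does not lift to $M$. Let $\beta$ be the connecting map of $0\to M\xrightarrow{\varpi}M\to\Mb\to0$. Then $x\mapsto\beta(x\cup y)$ is the required injection.
\end{proof}

\subsection{Shifting degrees in the boundary}

\begin{proposition}\label{prop_boundary}
Let $\tK=\tK^p\times\tG(\cO_{F^+,p})$ be neat, and let $K'$ be the image of $\tK\cap P(\A^\infty)$ in $G(\A^\infty)$. Regard $H^{n^2s}(K',V_\mu)$ as a $\tT$-module through $\cS$. Then it is a quotient of $H^d(P(F^+),I_{\tK}(\tV))$.
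\end{proposition}

\begin{proof}
\textbf{Step 1: the unipotent radical.} Let $U_p=U(\cO_{F^+,p})\cong\Z_p^d$. Let $\mathcal Z\subset F^{+,\times}$ be the group of elements which are units above $p$, viewed in the centre of $G$. Write $\tV=\bigotimes_\tau\tV_\tau$, and grade $\tV_\tau=\bigoplus_e\tV_\tau^e$ so that $z\in\mathcal Z$ acts on $\tV_\tau^e$ by $\tau(z)^e$. This gives a finite $P(\cO_{F^+,p})$-stable filtration of $\tV$, on whose graded pieces $U_p$ acts trivially. The continuous cohomology of $U_p$ on these pieces is the sum of the modules
\[
\bigotimes\nolimits_\tau\big(\wedge^{b_\tau}\mathfrak u_\tau^\vee\otimes\tV_\tau^{e_\tau}\big),\qquad\text{in degree }\textstyle\sum_\tau b_\tau,
\]
where $\mathfrak u_\tau$ is the Lie algebra of $U\times_\tau\cO$. Since $z$ maps to $\diag(z^{-1},z)$, it acts on such a module by $\prod_\tau\tau(z)^{e_\tau+2b_\tau}$.

For a given $\tau$, the smallest exponent $e_\tau+2b_\tau$ occurs only for $b_\tau=0$ and $e_\tau$ minimal. If $\tl_\tau=(x,y)$ with $x,y\in\Z^n$, the corresponding factor has highest weight $(x,y)$. The largest exponent occurs only for $b_\tau=n^2$ and $e_\tau$ maximal, and that factor has highest weight $(y-n,x+n)$. Take the first at the short embeddings and the second at the long ones. The result is a lattice in $V_\mu\otimes E$, placed in degree $n^2(f-s)$. It is isomorphic to $V_\mu$, because $\Vb_\mu$ is irreducible for $p>2h+n$.

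Any two exponents at $\tau$ differ by at most $4nB\leq p-2$. By \eqref{eq_digits}, no other module in the list has the same character of $\mathcal Z$ modulo $\varpi$. Let $\mathfrak z\subset\cO[\mathcal Z]$ be the maximal ideal given by this character. We conclude that
\begin{equation}\label{eq_unip}
H^b(U_p,\tV)_{\mathfrak z}\cong\begin{cases}V_\mu&b=d-n^2s,\\0&\text{otherwise.}\end{cases}
\end{equation}
The same filtration shows that $H^b(U_p,\tV)$ is unchanged if $U_p$ is replaced by a dense subgroup isomorphic to $\Z^d$ or $\Z_{(p)}^d$, regarded as a discrete group.

\textbf{Step 2: restriction to the Levi subgroup away from $p$.} Let $I=I_{\tK}(\tV)$, and let $I^0\subset I$ be the submodule of functions which are left invariant under $U(\A^{\infty,p})$. It is stable under $P(F^+)$ and $\tT$. Decompose $I$ and $I^0$ as products over the double cosets $U(\A^\infty)g\tK$. By strong approximation, the factor of $I$ at $g$ is coinduced to $U(F^+)$ from the lattice $\Lambda_g=U(F^+)\cap g\tK g^{-1}$, and the factor of $I^0$ is coinduced from $\Lambda_g\otimes\Z_{(p)}$. By the last remark of Step~1, the inclusion $I^0\subset I$ induces an isomorphism on the cohomology of $U(F^+)$, and hence on that of $P(F^+)$.

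Let $J$ be the module of functions $G(\A^{\infty,p})\times P(F^+_p)\to\tV$ which are equivariant on the right under $K'^p\times P(\cO_{F^+,p})$. Restriction of functions is a map $I^0\to J$, and extension by zero gives it a $P(F^+)$-equivariant section. At $v\in\Sigma$, the smooth functions on $U(F^+_{\bar v})\backslash\tG(F^+_{\bar v})$ are the parabolic induction of the smooth functions on $G(F^+_{\bar v})$, and restriction is evaluation at the identity. By Lemma~\ref{lem_hecke}(2), the map $I^0\to J$ is therefore equivariant for $\cS$. Thus $H^d(P(F^+),J)$ is a quotient of the $\tT$-module $H^d(P(F^+),I)$.

\textbf{Step 3: the spectral sequence.} Shapiro's lemma gives $H^b(U(F^+),J)=I_{K'}(H^b(U_p,\tV))$. We obtain a $\T$-equivariant spectral sequence
\[
H^a\big(K',H^b(U_p,\tV)\big)\Rightarrow H^{a+b}(P(F^+),J).
\]
For $z\in\mathcal Z$, consider the operator on $J$ which sends $\phi$ to the function $(g^p,g_p)\mapsto\phi(g^p,z^{-1}g_p)$. It commutes with $\T$. It is compatible with conjugation by $z$ on $P(F^+)$, which preserves $U(F^+)$ and is trivial on the quotient. Hence $\mathcal Z$ acts on the spectral sequence, and on the second page it acts through its action on $H^b(U_p,\tV)$. Localising at $\mathfrak z$ and using \eqref{eq_unip}, we find that $H^{n^2s}(K',V_\mu)$ is a direct summand of $H^d(P(F^+),J)$.
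\end{proof}

\subsection{Congruences with cusp forms}
For a character $\psi\colon\Gamma_F\to k^\times$, put
\[
\rb_\psi=(\rb\otimes\psi)\oplus(\rb\otimes\psi)^{c,\vee}\bar\kappa^{1-2n},
\]
and let $\tm_\psi\subset\tT$ be the maximal ideal defined by its traces. Let $S(\psi)$ be the set of rational primes above which $\psi$ ramifies. We call $\psi$ \emph{admissible} if it equals $\prod_\tau\bar\tau^{-a_\tau}$ on $\cO_{F,p}^\times$ and $\rb_\psi$ has a Taylor--Wiles prime.

Fix a prime $\nu>n^2$ different from $p$, and assume that $k$ contains the $\nu$-th roots of unity. By the Grunwald--Wang theorem, there are characters $\Gamma_F\to\mu_\nu(k)$ with any prescribed restrictions at finitely many places.

\begin{lemma}\label{lem_psi}
Let $S'$ be a finite set of primes. After enlarging $E$, there is an admissible $\psi$ which is unramified above $S'\setminus\{p\}$ and for which $\rb_\psi$ has a Taylor--Wiles prime $\ell_0\notin S'$.
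\end{lemma}

\begin{proof}
By Chevalley's theorem \cite{Che}, there is an ideal $\mathfrak a$, prime to $p$ and to $S'$, such that $\prod\bar\tau^{-a_\tau}$ is trivial on the units congruent to $1$ modulo $\mathfrak a$. Since $\bar k^\times$ is divisible, this character extends to a ray class character $\psi$ modulo $p\mathfrak a$. Choose a Taylor--Wiles prime $\ell_0\notin S'\cup S(\psi)$ for $\rb$. For $v\mid\ell_0$, the eigenvalues of $\rb_\psi(\Frob_v)$ are distinct as soon as $\psi(\Frob_v)\psi(\Frob_{v^c})$ avoids a set of at most $n^2$ values. The conditions at $v$ and $v^c$ are the same. We can meet them all by twisting with a $\mu_\nu$-valued character which is unramified above $S'\cup\{p\}$.
\end{proof}

\begin{proposition}\label{prop_cusp}
Let $\psi$ be admissible and let $\tK=\tK^p\times\tG(\cO_{F^+,p})$ be neat. Then $H^d(\tK,\tV)_{\tm_\psi}\otimes_\cO\Qpb$ is contained in the cuspidal cohomology.
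\end{proposition}

\begin{proof}
We follow the proof of \cite[Thm.~2.4.11]{ACC}, but exclude the Siegel parabolic in a different way. By \cite{Fra,FS}, the cohomology with complex coefficients is a direct sum indexed by cuspidal supports, and on each summand the spherical Hecke operators have the eigenvalues of the induced representation. The infinitesimal character of a cuspidal support is determined by $\tl$ up to the Weyl group. It is therefore regular and integral, so the factors of the support have Galois representations. If the support lies on a proper Levi subgroup not conjugate to $G$, the resulting $2n$-dimensional representation has at least three constituents. Such a summand vanishes at $\tm_\psi$.

Suppose that a support on $G$ contributes. It is given by a regular algebraic cuspidal representation $\pi'$ of $\GL_n(\A_F)$ which is unramified above $p$. The weight of $\pi'$ is obtained from $\tl$ by the dot action of the Weyl group, so its entries have absolute value at most $B$. Moreover, $\bar r_\iota(\pi')$ is one of the two constituents of $\rb_\psi$.

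The character $\det r_\iota(\pi')$ comes from an algebraic Hecke character unramified above $p$. On $\cO_{F,p}^\times$ it therefore equals $\prod_\tau\tau^{-c_\tau}$, where $|c_\tau|\leq2nB$ and $c_\tau+c_{\tau c}$ is independent of $\tau$. The same applies to $\det\rho$. Hence the determinant of either constituent of $\rb_\psi$ equals $\prod_\tau\bar\tau^{-c'_\tau}$ on $\cO_{F,p}^\times$, where $|c'_\tau|\leq2nB$ and $c'_\tau+c'_{\tau c}$ differs from $\pm n(a_\tau+a_{\tau c})$ by a constant. By \eqref{eq_digits} we have $c_\tau=c'_\tau$ for all $\tau$. This is impossible, since $a_\tau+a_{\tau c}$ depends on $\tau$.
\end{proof}

From now on, $K$, $S$ and $\theta$ are as in Theorem~\ref{thm_lgc}. The existence of $\theta$ implies that $H^{q_0}(K,\Vb_\lambda)_\m\neq0$.

\begin{proposition}\label{prop_cong}
Let $\psi$ be admissible. There are representations $r_1,\dots,r_e\colon\Gamma_{F,S\cup S(\psi)}\to\GL_{2n}(\Qpb)$, a finite $\cO$-subalgebra $R\subset\Qpb^{\,e}$, and an $\cO$-algebra homomorphism $\tilde\theta\colon R\to k[\epsilon]$, with the following properties.
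\begin{enumerate}
\item Each $r_i$ is crystalline above $p$, with Hodge--Tate weights in $[-B,B]$.
\item The function $(\tr r_i)_i$ takes values in $R$. Its composite $T_\psi$ with $\tilde\theta$ satisfies
\[
T_\psi(\sigma)=\psi(\sigma)\,\theta(t_v(\sigma))+\psi^c(\sigma)^{-1}\,\theta(t'_v(\sigma))\qquad\text{for }v\in\Sigma,\ \sigma\in W_v.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $[\psi]$ be the Teichm\"uller lift of $\psi$. Let $V'$ be the $K$-module $V_\mu$ twisted by $g\mapsto[\psi](\det g^p)^{-1}$, and put $M=I_K(V')$. Then $\overline{V'}=\Vb_\lambda\otimes(\psi\circ\det)^{-1}$, so multiplication by the function $\psi\circ\det$ is an isomorphism of $\GL_n(F)$-modules $I_K(\Vb_\lambda)\to\Mb$. By Lemma~\ref{lem_hecke}(1), the operator $t_v(\sigma)$ on $\Mb$ corresponds to $\psi(\sigma)t_v(\sigma)$ on $I_K(\Vb_\lambda)$. Let $\mathfrak n$ be the corresponding twist of $\m$, and put $\mathcal H=H^{q_0}(\GL_n(F),\Mb)_{\mathfrak n}$.

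We check the hypotheses of Lemma~\ref{lem_shift} for $\cG=\GL_n(F)$, $Z=F^\times\cap K$ and $q=q_0$. The group $Z$ has rank $f-1$ and no $p$-torsion. Since $F^\times/\cO_F^\times$ is free, (a) shows that every homomorphism $Z\to k$ extends to $F^\times$. As $p\nmid n$, it then extends to $\cG$ by means of the determinant. The group $Z$ acts on $M$ by the central character $\chi$ of $V'$. This character is trivial modulo $\varpi$, because $\mathcal H\neq0$. On a subgroup of finite index in $\cO_{F^+}^\times$ it equals $\prod_\tau\tau^{na_{\tilde\tau}}$, so it is non-trivial by Dirichlet's unit theorem. The vanishing hypothesis is (b).

We have $q_0<n^2s\leq q_0+f-1$, because $f>n^2$. The lemma therefore gives the first of the injections
\[
\mathcal H\hookrightarrow H^{n^2s}(K,V')_{\mathfrak n}\hookrightarrow H^{n^2s}(K',V_\mu)_{\mathfrak n}.
\]
In the second, $K'=\{g\in K\mid g\equiv1\bmod N,\ \psi(\det g^p)=1\}$, which is normal in $K$ of index prime to $p$.

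Choose a multiple $N'$ of $N$, supported on $(S\cup S(\psi))\setminus\{p\}$, such that $K'$ contains the principal congruence subgroup of level $N'$. Let $\tK$ be the product of $K'$ and the principal congruence subgroup of $\tG$ of level $N'$. It is neat since $N\geq3$, and $\tK\cap P(\A^\infty)$ has image $K'$. As a $\tT$-module, $\mathcal H$ is supported at $\tm_\psi$. By Proposition~\ref{prop_boundary} and Theorem~\ref{thm_cs}, it is a subquotient of $H^d(\tK,\tV)_{\tm_\psi}$.

Let $R$ be the image of $\tT$ in the endomorphism ring of $H^d(\tK,\tV)_{\tm_\psi}$. Consider the homomorphism $\tT\to k[\epsilon]$ which sends $\tilde t_v(\sigma)$ to the right-hand side of (2). It kills the annihilator of $\mathcal H$, so it factors through a map $\tilde\theta\colon R\to k[\epsilon]$. By Theorem~\ref{thm_cs} and Proposition~\ref{prop_cusp}, the algebra $R$ is $\cO$-flat and reduced, and each of its $\Qpb$-points comes from a cuspidal representation with $\tK$-fixed vectors. Let the $r_i$ be their Galois representations, given by Theorem~\ref{thm_unitary}. The function $(\tr r_i)_i$ takes values in $R$ on $W_v$ for $v\in\Sigma$, and hence everywhere by the Chebotarev density theorem.
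\end{proof}

\subsection{Proof of Theorem~\ref{thm_lgc}}
Fix an admissible $\psi$ and a Taylor--Wiles prime $\ell_0$ for $\rb_\psi$, and put $S_0=S\cup S(\psi)$. Let $\mathcal X$ be the group of characters $\chi\colon\Gamma_F\to\mu_\nu(k)$ which are unramified above $p$ and trivial at the places above $\ell_0$. For $\chi\in\mathcal X$, the character $\psi\chi$ is admissible. For $v\in\Sigma$ and $\sigma\in W_v$, put
\[
D_v(\sigma)=\psi(\sigma)\theta(t_v(\sigma)),\qquad D'_v(\sigma)=\psi^c(\sigma)^{-1}\theta(t'_v(\sigma)).
\]
Then Proposition~\ref{prop_cong} gives
\begin{equation}\label{eq_twist}
T_{\psi\chi}(\sigma)=\chi(\sigma)D_v(\sigma)+\chi^c(\sigma)^{-1}D'_v(\sigma).
\end{equation}

\textbf{Step 1: the $D_v$ come from a function on $\Gamma_{F,S_0}$.} On the open and closed subset $\Omega_\chi\subset\Gamma_{F,S_0\cup S(\chi)}$ where $\chi\chi^c\neq1$, define the locally constant class function
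\[
D_\chi=\frac{\chi^cT_{\psi\chi}-T_\psi}{\chi\chi^c-1}.
\]
By \eqref{eq_twist}, $D_\chi(\sigma)=D_v(\sigma)$ whenever $\sigma\in W_v$ maps into $\Omega_\chi$. By Chebotarev, any two of the $D_\chi$, pulled back to $\Gamma_F$, agree where both are defined.

Call $\chi$ \emph{lopsided} if there is a place $u$, not above $S_0$, such that $\chi$ is ramified at $u$ and unramified at $u^c$. In that case the inertia groups at $u$ and $u^c$ show that
\begin{equation}\label{eq_onto}
(\mathrm{pr},\chi,\chi^c)\colon\Gamma_F\to\Gamma_{F,S_0}\times\mu_\nu\times\mu_\nu\quad\text{is surjective.}
\end{equation}
In particular, $\Omega_\chi$ surjects onto $\Gamma_{F,S_0}$.

Fix a lopsided $\chi_1\in\mathcal X$, and let $\chi_2\in\mathcal X$ be any lopsided character unramified above $S(\chi_1)$. Put $S_i=S_0\cup S(\chi_i)$. Since $S_1\cap S_2=S_0$, the group $\Gamma_F$ surjects onto the fibre product of $\Gamma_{F,S_1}$ and $\Gamma_{F,S_2}$ over $\Gamma_{F,S_0}$. Hence $D_{\chi_1}(g_1)=D_{\chi_2}(g_2)$ whenever $g_1\in\Omega_{\chi_1}$ and $g_2\in\Omega_{\chi_2}$ have the same image in $\Gamma_{F,S_0}$. Both functions are therefore pulled back from one locally constant class function
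\[
D\colon\Gamma_{F,S_0}\to k[\epsilon],
\]
which does not depend on $\chi_2$.

Let $v\in\Sigma$ with $v\nmid\ell_0$. We may choose $\chi_2$ to be unramified at $v$ and $v^c$, with $\chi_2\chi_2^c(\Frob_v)\neq1$. It follows that
\begin{equation}\label{eq_D}
D(\sigma)=D_v(\sigma)\quad\text{for all }\sigma\in W_v\text{ of degree prime to }\nu.
\end{equation}
Put $D'=T_\psi-D$. By Chebotarev, $T_{\psi\chi_1}=\chi_1D+(\chi_1^c)^{-1}D'$. For the same reason, the reductions of $D$ and $D'$ modulo $\epsilon$ are the traces of the two constituents of $\rb_\psi$.

\textbf{Step 2: $D$ and $D'$ are traces of representations.} By \eqref{eq_onto}, the function
\[
(g,x,y)\mapsto xD(g)+yD'(g)
\]
on $\Gamma_{F,S_0}\times\mu_\nu\times\mu_\nu$ is a pseudocharacter of dimension $2n$. Write down the pseudocharacter identity for $2n+1$ elements $(g_i,x_i,y_i)$. For fixed $g_i$, it says that a certain polynomial, of degree at most one in each $x_i$ and each $y_i$, vanishes whenever the variables lie in $\mu_\nu$. This polynomial must be zero. Setting all $x_i=1$ and all $y_i=0$, we find that $D$ is a pseudocharacter of dimension at most $2n$.

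The dimension equals $D(1)$ in $k[\epsilon]$ \cite[\S2]{Rou}. Since $D(1)\equiv n\bmod\epsilon$ and $p>2n$, the dimension is $n$. By \cite{Nys,Rou}, $D$ is the trace of a lift $\rho_1\colon\Gamma_{F,S_0}\to\GL_n(k[\epsilon])$ of $\rb\otimes\psi$. In the same way, $D'$ is the trace of a lift $\rho_2$ of the other constituent.

Put $\rho_\theta=\rho_1\otimes\psi^{-1}$. By \eqref{eq_D}, it satisfies (1) at all $v\nmid\ell_0$. In particular its trace does not depend on $\psi$ or $\ell_0$. By Lemma~\ref{lem_psi}, we can make these choices so that a given prime $\ell\neq p$ lies outside $S(\psi)\cup\{\ell_0\}$. Hence $\rho_\theta$ is unramified outside $S$, and (1) holds for all $v\in\Sigma$.

\textbf{Step 3: the places above $p$.} Use the notation of Proposition~\ref{prop_cong} for $\psi$, and let $\mathcal A$ be the image of $R[\Gamma_F]$ in $\prod_iM_{2n}(\Qpb)$. This is a finite flat $\cO$-algebra. With $\Gamma_F$ acting by left multiplication, it is a lattice in a representation which is crystalline above $p$, with Hodge--Tate weights in $[-B,B]$.

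Let $R$ act on $\rho_1$ and $\rho_2$ through $\tilde\theta$, and let $x$ lie in the kernel of $R[\Gamma_F]\to\mathcal A$. For every $g\in\Gamma_F$ we have $\tr r_i(xg)=0$ for all $i$, and so
\[
\tr\big(\rho_1(x)\rho_1(g)\big)+\tr\big(\rho_2(x)\rho_2(g)\big)=0.
\]
The reductions of $\rho_1$ and $\rho_2$ are absolutely irreducible. They are not isomorphic, as the Frobenius eigenvalues above $\ell_0$ show. By Nakayama's lemma, the pairs $(\rho_1(g),\rho_2(g))$ span $M_n(k[\epsilon])\times M_n(k[\epsilon])$ over $k[\epsilon]$. It follows that $\rho_1(x)=0$.

Thus $\rho_1$ is a finite $\mathcal A$-module, and so a quotient of a finite sum of copies of $\mathcal A$. For $v\mid p$, the character $\bar\xi_v\psi^{-1}$ of $\Gamma_{F_v}$ is unramified. Twisting by its Teichm\"uller lift, we see that $\rho_\theta|_{\Gamma_{F_v}}\otimes\bar\xi_v$ is a quotient of a crystalline lattice with weights in $[-B,B]$. This proves (2). \qed

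\section{Adjoint Selmer groups and the conjecture of Bloch and Kato}\label{sec_main}

We now state the main theorem. Write $F^{\mathrm{nc}}$ for the normal closure of $F$ over $\Q$.

\begin{theorem}\label{thm_main}
Let $F$ be any totally real or CM field, let $n\geq2$, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$. There is a constant $C=C(\pi)$ with the following property. Let $p>C$, let $\iota\colon\Qpb\cong\C$, and let $\rho\colon\Gamma_F\to\GL_n(\cO)$ be a model of $r_\iota(\pi)$. Suppose that:
\begin{enumerate}
\item the group $\rb(\Gamma_{F^{\mathrm{nc}}(\zeta_p)})$ is absolutely irreducible, and the proportion of its elements which have a repeated eigenvalue is less than $1/C$;
\item $H^0(F_v,\ad\rb(1))=0$ at every finite place $v$ where $\pi$ is ramified.
\end{enumerate}
Then $\Sel(F,\ad\rho)=0$.
\end{theorem}

\begin{remark}
The two hypotheses enter as follows.
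\begin{itemize}
\item \emph{The image.} Hypothesis (1) provides Taylor--Wiles primes. It takes the place of the enormous image hypothesis of \cite{CGH}. By Lemma~\ref{lem_count}, it holds for large $p$ whenever the image of $\rb$ contains $\SL_n(\F_p)$.
\item \emph{The ramified places.} Hypothesis (2) allows us to impose no local condition at these places. For large $p$, it follows from the assumption made in \cite{CGH} that $\pi_v$ is a twist of the Steinberg representation and that inertia acts on $\rb$ through a regular unipotent element.
\end{itemize}
For a general $\pi$ we do not prove that these hypotheses hold for almost all $p$. We verify them for symmetric powers in \S\ref{ssec_sym}.
\end{remark}

In \S\S\ref{ssec_tw}--\ref{ssec_classes} we return to a field $F$, an integer $N$ and a prime $p$ as in Section~\ref{sec_prelim}, with the conductor of $\pi$ dividing $N$. We let $S$ be the set of primes dividing $pN$, and we assume that $k$ contains the eigenvalues of all elements of $\rb(\Gamma_F)$.

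\subsection{Taylor--Wiles primes}\label{ssec_tw}
We need the Frobenius to be regular at all places above a rational prime at once. We obtain this by counting.

\begin{lemma}\label{lem_tw}
Suppose that $p>[F:\Q]$, and that hypothesis (1) of Theorem~\ref{thm_main} holds with $C=2n^2[F:\Q]$. Then $\rb$ has infinitely many Taylor--Wiles primes. For each non-zero $x\in H^1(\Gamma_{F,S},\ad\rb(1))$, there is a place $v$ above a Taylor--Wiles prime with $x|_{\Gamma_{F_v}}\neq0$.
\end{lemma}

\begin{proof}
Put $L=F^{\mathrm{nc}}(\zeta_p)$. Call $\sigma\in\Gamma_L$ \emph{regular} if $\rb(g\sigma g^{-1})$ has distinct eigenvalues for each of the $[F:\Q]$ cosets $g\in\Gamma_F\backslash\Gamma_\Q$. By hypothesis, the elements which are not regular have measure less than $1/(2n^2)$. The first assertion follows from the Chebotarev density theorem over $\Q$.

The degree $[L:F]$ is prime to $p$, so $x|_{\Gamma_L}\neq0$. Thus $(1+\epsilon x)\rb$ is a non-trivial deformation of the absolutely irreducible representation $\rb|_{\Gamma_L}$. By \cite{Car}, the function $\phi(\sigma)=\tr(x(\sigma)\rb(\sigma))$ on $\Gamma_L$ is not zero. Its translates are linear forms in $(1+\epsilon x(\sigma))\rb(\sigma)\in M_n(k[\epsilon])$, so they span a space of dimension at most $2n^2$.

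Choose translates of $\phi$ one after another, each non-zero at a point where all the previous ones vanish, until their supports cover $\Gamma_L$. They are linearly independent, so there are at most $2n^2$ of them. The support of $\phi$ therefore has measure at least $1/(2n^2)$, and it contains a regular element $\sigma$. By Chebotarev, there is a place $v$ above a Taylor--Wiles prime with $\phi(\Frob_v)=\phi(\sigma)\neq0$. The restriction of $x$ to $\Gamma_{F_v}$ is then not a coboundary.
\end{proof}

\subsection{Cohomology at minimal level}
Let $K\subset\GL_n(\widehat\cO_F)$ be the subgroup of matrices whose last row is congruent to $(0,\dots,0,1)$ modulo the conductor of $\pi$. By the theory of new vectors, $(\pi^\infty)^K$ is a line. The next result is a variant of \cite[Lem.~3.1]{CGH}.

\begin{proposition}\label{prop_base}
For all but finitely many $p$, and all $\iota$, the space $H^i(K,\Vb_\lambda)_\m$ is zero for $i<q_0$, has dimension $1$ for $i=q_0$, and has dimension $l_0$ for $i=q_0+1$.
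\end{proposition}

\begin{proof}
The group $H^i(K,V_\lambda)$ is a finite sum of cohomology groups of arithmetic groups. The representation $V_\lambda$ has a model over a localisation of the ring of integers of a number field, and the cohomology of this model is finitely generated. So for almost all $p$, the groups $H^i(K,V_\lambda)$ with $i\leq q_0+2$ are torsion free.

Consider the operators $t_v(\Frob_v)$ on the cohomology with complex coefficients, for the places $v\nmid N$ whose residue characteristic splits in $F_0$. They have finitely many systems of eigenvalues, all algebraic. By \cite{Fra,FS} and Theorem~\ref{thm_gln}, each system is given by the traces of a semisimple Galois representation attached to a cuspidal support. Suppose that the system is that of $\pi$. Then the two Galois representations are isomorphic by Chebotarev, so the cuspidal support is $\pi$ by \cite{JS}. By multiplicity one and \cite[Lem.~3.14]{Clo}, the generalised eigenspace of this system vanishes below degree $q_0$ and has dimension $\binom{l_0}{i}$ in degree $q_0+i$.

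Each of the other systems differs from that of $\pi$ at some $v$ by a non-zero algebraic number. For almost all $p$ these finitely many numbers are $p$-adic units, and then the other systems vanish after localising at $\m$.
\end{proof}

\subsection{Ramified classes}\label{ssec_classes}
Assume the standing hypotheses of Section~\ref{sec_lgc} and the conclusion of Proposition~\ref{prop_base}. Let $S_Q$ be a finite set of Taylor--Wiles primes for $\rb$, and let $Q$ be the set of all places of $F$ above them. Thus $Q\subset\Sigma$. Put
\[
H^1_Q=\{x\in H^1(\Gamma_{F,S\cup S_Q},\ad\rb)\mid x|_{\Gamma_{F_v}}\in\cL_v\text{ for all }v\mid p\},\qquad \Delta_Q=\prod_{v\in Q}(k_v^\times)^n.
\]
For $v\in Q$, order the eigenvalues $\alpha_{v,1},\dots,\alpha_{v,n}$ of $\rb(\Frob_v)$. They are distinct and $q_v\equiv1\bmod p$, so only the diagonal part of $\ad\rb$ has local cohomology:
\[
H^1(F_v,\ad\rb)=\Hom(F_v^\times,k)^n.
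\]
Restriction to $\cO_{F_v}^\times$ therefore gives an exact sequence
\begin{equation}\label{eq_res}
0\to H^1_\emptyset\to H^1_Q\xrightarrow{\ \res\ }\Hom(\Delta_Q,k),
\end{equation}
whose last term has dimension $n|Q|$.

\begin{proposition}\label{prop_classes}
The image of $\res$ has dimension at least $n|Q|-l_0$.
\end{proposition}

\begin{proof}
Let $K_1\subset K_0\subset K$ be the subgroups of pro-$v$ Iwahori level and of Iwahori level at the places $v\in Q$, so that $K_0/K_1=\Delta_Q$. Let $\T_Q$ be the commutative algebra obtained from $\T$ by adjoining the operators $u_{v,i}(x)$ of Lemma~\ref{lem_hecke}(3), for $v\in Q$. Let $\m_Q$ be the maximal ideal above $\m$ given by $u_{v,i}(x)\mapsto\alpha_{v,i}^{v(x)}$. Put $M_0=I_{K_0}(\Vb_\lambda)$, and write $H^i(-)$ for the cohomology of $\GL_n(F)$.

\textbf{Step 1: Iwahori level.} Since $q_v\equiv1\bmod p$, the Iwahori--Hecke algebra at $v\in Q$ over $k$ is the group algebra of $\Z^n\rtimes S_n$. The spherical vectors are the invariants of $S_n$, whose order is prime to $p$; see \cite[\S5]{KT}. The space $H^i(M_0)_\m$ is the direct sum of its localisations at the orderings of the $\alpha_{v,j}$, and $\prod_{v\in Q}S_n$ permutes these summands simply transitively. Each summand is therefore isomorphic to $H^i(K,\Vb_\lambda)_\m$. Hence $H^i(M_0)_\m=0$ for $i<q_0$, and
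\[
\dim H^{q_0}(M_0)_{\m_Q}=1,\qquad\dim H^{q_0+1}(M_0)_{\m_Q}=l_0.
\]

\textbf{Step 2: lifting the eigenclass.} For $w\in\Hom(\Delta_Q,k)$, let
\[
M(w)=\{\phi\in I_{K_1}(\Vb_\lambda)\otimes_kk[\epsilon]\mid\phi(g\delta)=(1+\epsilon w(\delta))\phi(g)\text{ for }\delta\in\Delta_Q\}.
\]
There is an exact sequence of $\T_Q[\GL_n(F)]$-modules
\[
0\to M_0\xrightarrow{\ \epsilon\ }M(w)\to M_0\to0.
\]
It is obtained by applying the exact functor $A\mapsto I_{K_0}(\Vb_\lambda\otimes A)$ to the self-extension of the trivial $k[\Delta_Q]$-module with class $-w$. Its connecting map
\[
\partial_w\colon H^{q_0}(M_0)_{\m_Q}\to H^{q_0+1}(M_0)_{\m_Q}
\]
is therefore linear in $w$. By Step~1, the subspace $Y=\{w\mid\partial_w=0\}$ has dimension at least $n|Q|-l_0$. We shall show that $Y$ lies in the image of $\res$.

Let $w\in Y$. The long exact sequence shows that $H^{q_0}(M(w))_{\m_Q}$ has dimension $2$ and that $\epsilon$ acts non-trivially on it. It is thus free of rank one over $k[\epsilon]$, and $\T_Q$ acts on it by a homomorphism $\theta\colon\T_Q\to k[\epsilon]$. Writing $w_{v,i}$ for the components of $w$, we have
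\begin{equation}\label{eq_diamond}
\theta(u_{v,i}(x))=1+\epsilon w_{v,i}(x)\qquad\text{for }x\in\cO_{F_v}^\times.
\end{equation}

\textbf{Step 3: the Galois representation.} Let $K_w\subset K_0$ be the kernel of $w$. We check the hypotheses of Theorem~\ref{thm_lgc} for $K_w$, the set $S\cup S_Q$ and $\theta|_\T$.

An element $z$ of $F^\times\cap K_0=F^\times\cap K$ acts on $M(w)$ by an element of $k^\times$ multiplied by $1-\epsilon w(z)$. It acts trivially on the free $k[\epsilon]$-module $H^{q_0}(M(w))_{\m_Q}$, so $w(z)=0$. Hence $F^\times\cap K_w=F^\times\cap K$, and the index of this group in $\cO_F^\times$ divides $|(\cO_F/N)^\times|$. This gives (a).

Since $K_0/K_w$ is a $p$-group, the $\T[\GL_n(F)]$-module $I_{K_w}(\Vb_\lambda)$ is a successive extension of copies of $M_0$. With Step~1, this gives (b). The quotient of $I_{K_w}(\Vb_\lambda)\otimes k[\epsilon]$ by $M(w)$ is also such an extension, so its cohomology in degree $q_0-1$ vanishes at $\m$. Thus
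\[
H^{q_0}(M(w))_\m\hookrightarrow H^{q_0}(K_w,\Vb_\lambda)_\m\otimes_kk[\epsilon],
\]
and $\theta$ kills the annihilator of $H^{q_0}(K_w,\Vb_\lambda)_\m$ in $\T$. Theorem~\ref{thm_lgc} now provides a lift $\rho_\theta$ whose class $x_w$ lies in $H^1_Q$.

\textbf{Step 4: its ramification.} Fix $v\in Q$. Let $c_1,\dots,c_n\in\Hom(W_v,k)$ be the components of $x_w$ at $v$, and define $d_i\in\Hom(W_v,k)$ by
\[
\theta(u_{v,i}(\Art^{-1}\sigma))=\alpha_{v,i}^{\deg\sigma}\big(1+\epsilon d_i(\sigma)\big).
\]
Let $\gamma$ lie in the inertia group. Theorem~\ref{thm_lgc}(1) and Lemma~\ref{lem_hecke}(3) give
\[
\sum_i\alpha_{v,i}^j\,(c_i-d_i)(\Frob_v^j\gamma)=0\qquad\text{for }j=1,\dots,n.
\]
Subtracting the same equation for $\gamma=1$, we get $\sum_i\alpha_{v,i}^j(c_i-d_i)(\gamma)=0$. The $\alpha_{v,i}$ are distinct and non-zero, so $c_i(\gamma)=d_i(\gamma)$ for all $i$. By \eqref{eq_diamond}, this says that $\res(x_w)=w$.
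\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We first enlarge $F$, independently of $p$. Let $S_{\mathrm{ram}}$ be the set of primes above which $F$ or $\pi$ ramifies. Choose an imaginary quadratic field $F_0$, and a cyclic field $F_1/\Q$ of prime degree greater than $n^2$, in both of which all primes of $S_{\mathrm{ram}}$ split. Then $F'=FF_0F_1$ is a CM field as in Section~\ref{sec_prelim}. Each of the two cyclic steps from $F$ to $F'$ is ramified at a place where the automorphic representation is not. The base change of $\pi$ to $F'$ is therefore cuspidal \cite{ArCl}.

Hypothesis (2) is preserved, because the ramified places of $\pi$ split in $F'$. Suppose that $p$ is unramified in $F_0F_1$. The field cut out by $\rb$ over $F^{\mathrm{nc}}(\zeta_p)$ is unramified outside $S_{\mathrm{ram}}\cup\{p\}$, so it is linearly disjoint from $F_0F_1$. Hence the group in (1) is unchanged. For $p\nmid[F':F]$, restriction to $F'$ is injective on Selmer groups. We may therefore assume that $F=F'$.

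Fix $N$ as above. Choose $C\geq2n^2[F:\Q]$ so large that every prime $p>C$ has the following properties:
\begin{itemize}
\item $p\nmid N\cdot|\GL_n(\cO_F/N)|$ and $p>4nB+1$;
\item the conclusion of Proposition~\ref{prop_base} holds;
\item $H^0(F_v,\ad\rb(1))=0$ at each $v\mid N$ where $\pi_v$ is unramified.
\end{itemize}
The last condition can be met by Theorem~\ref{thm_gln}(1). Indeed, the Satake parameters $\beta_i$ of such a $\pi_v$ are algebraic numbers, and $\beta_i\neq q_v\beta_j$ for all $i$ and $j$ because $\pi_v$ is generic.

Let $p>C$ satisfy (1) and (2). By Lemma~\ref{lem_tw}, the standing hypotheses of Section~\ref{sec_lgc} hold, and we can choose $Q$ so that
\[
H^1(\Gamma_{F,S},\ad\rb(1))\to\prod_{v\in Q}H^1(F_v,\ad\rb(1))
\]
is injective. The Selmer group dual to $H^1_Q$ is contained in the kernel of this map, so it vanishes.

We now apply the Greenberg--Wiles formula. By (1), and since $\zeta_p\notin F$, we have $H^0(F,\ad\rb)=k$ and $H^0(F,\ad\rb(1))=0$. The places above $p$ contribute $fn(n-1)$, by Lemma~\ref{lem_fl}(1). The $f$ complex places contribute $-fn^2$. A place $v\nmid p$ at which no condition is imposed contributes $\dim H^0(F_v,\ad\rb(1))$, which is $0$ for $v\mid N$ and $n$ for $v\in Q$. Hence
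\[
\dim H^1_Q=1+fn(n-1)-fn^2+n|Q|=n|Q|-l_0.
\]
By Proposition~\ref{prop_classes} and \eqref{eq_res}, it follows that $H^1_\emptyset=0$.

An element of $\Sel(F,\ad\rho)$ killed by $\varpi$ is the image of a class in $H^1(\Gamma_{F,S},\ad\rb)$. By Lemma~\ref{lem_fl}(2), this class lies in $H^1_\emptyset$. Thus the torsion module $\Sel(F,\ad\rho)$ has no $\varpi$-torsion, and it is zero.
\end{proof}

\subsection{Symmetric powers}\label{ssec_sym}

\begin{lemma}\label{lem_count}
Let $H\subset\GL_e(k)$ be a subgroup containing $\SL_e(\F_p)$, and let $\Phi$ be a non-zero homogeneous polynomial of degree $\delta$ on $M_e$, with coefficients in $k$. The proportion of elements of $H$ on which $\Phi$ vanishes is at most $2e\delta/(p-1)$.
\end{lemma}

\begin{proof}
It suffices to treat a single coset $g_0\SL_e(\F_p)$. The polynomial $g\mapsto\Phi(g_0g)$ has at most $\delta p^{e^2-1}$ zeros in $M_e(\F_p)$, and its zero set is stable under scalars. A line meets $\SL_e(\F_p)$ in at most $e$ points. So there are at most $e\delta p^{e^2-1}/(p-1)$ zeros in $\SL_e(\F_p)$, and this group has order at least $p^{e^2-1}/2$.
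\end{proof}

\begin{corollary}\label{cor_sym}
Let $F$ be a totally real or CM field and let $m\geq1$. Let $(\Lambda_{\mathfrak p})_{\mathfrak p}$ be one of the following systems of rank two lattices:
\begin{enumerate}
\item the Tate modules of an elliptic curve $\cE/F$ with $\End(\cE_{\overline F})=\Z$;
\item stable lattices in the $\mathfrak p$-adic representations of a non-CM elliptic newform of weight at least $2$.
\end{enumerate}
Then $\Sel\big(F,\Sym^{2m}\Lambda_{\mathfrak p}\otimes(\det\Lambda_{\mathfrak p})^{-m}\big)=0$ for all but finitely many $\mathfrak p$.
\end{corollary}

\begin{proof}
Put $n=m+1$. For $p>2m$ there is a decomposition
\begin{equation}\label{eq_cg}
\ad(\Sym^m\Lambda_{\mathfrak p})=\bigoplus_{i=0}^m\Sym^{2i}\Lambda_{\mathfrak p}\otimes(\det\Lambda_{\mathfrak p})^{-i},
\end{equation}
so it suffices to treat the left-hand side. We may replace $F$ by a fixed finite CM extension. By potential automorphy (\cite[Thm.~7.1.11]{ACC} in case (1) and \cite[Thm.~5.4.1]{BLGGT} in case (2)), we may thus assume that the system $\Sym^m\Lambda_{\mathfrak p}^\vee$ is attached to a regular algebraic cuspidal representation $\pi$ of $\GL_n(\A_F)$. It remains to check the hypotheses of Theorem~\ref{thm_main} for almost all $\mathfrak p$.

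By \cite{Ser} and \cite{Rib}, the image of $\Gamma_{F^{\mathrm{nc}}(\zeta_p)}$ on $\overline\Lambda_{\mathfrak p}$ contains a conjugate of $\SL_2(\F_p)$ for almost all $\mathfrak p$. This group acts absolutely irreducibly on $\Sym^m$ when $p>m$. Now apply Lemma~\ref{lem_count} with $e=2$, taking for $\Phi(g)$ the discriminant of the characteristic polynomial of $\Sym^mg$. This gives hypothesis (1) for large $p$.

Fix a finite place $v$. To check hypothesis (2) we may replace $F_v$ by a fixed finite extension, so there are two cases. In the first, the system is unramified at $v$. The Frobenius eigenvalues on $\ad(\Sym^m\Lambda_{\mathfrak p})(1)$ are then fixed algebraic numbers of absolute value $q_v^{-1}$. For almost all $\mathfrak p$, none of them is congruent to $1$.

In the second case, $\Lambda_{\mathfrak p}\otimes\Q$ is a twist of a ramified extension of $1$ by $\kappa$. For almost all $\mathfrak p$, inertia acts on $\overline\Lambda_{\mathfrak p}$, up to scalars, through a non-trivial unipotent group. For an elliptic curve this follows from Tate's uniformisation, as soon as $p$ does not divide the valuation of the $j$-invariant. For a newform it follows from level lowering \cite{Dia}: otherwise a fixed twist of the form would be congruent, modulo infinitely many $\mathfrak p$, to one of finitely many newforms of smaller level. For $p>2m$, the inertia invariants in the reduction of the $i$-th summand of \eqref{eq_cg} are then a line with character $\bar\kappa^i$. So $H^0(F_v,\ad\rb(1))=0$ once $p\nmid q_v^{i+1}-1$ for $0\leq i\leq m$.
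\end{proof}

Case (1), together with Flach's duality \cite{Fl90}, is Theorem~\ref{thm_intro}. Since $F$ may be enlarged, the same conclusions hold after twisting by any Artin representation which is cut out by a CM field, and in particular by any Dirichlet character.

\end{document}
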